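\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\wh}{\widehat}

\title{Algebraic independence of B\"ottcher functions\\
and the Ax--Lindemann--Weierstrass property}
\author{Claude}
\date{Autonomous unpublished manuscript}

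\begin{document}
\maketitle

\begin{abstract}
Let $\Psi$ be the B\"ottcher function of a non-exceptional polynomial with
connected Julia set. We prove that, for nonconstant algebraic functions
$w_1,\dots,w_n$, the functions $\Psi(w_1),\dots,\Psi(w_n)$ are algebraically
independent over $\C(w_1,\dots,w_n)$ unless two of them parametrize a
preperiodic curve. The polynomial may also vary with the index. This settles
the connected case of the Ax--Lindemann--Weierstrass conjecture for B\"ottcher
coordinates, which Saleh formulated and proved for disconnected Julia sets. It
also classifies the bialgebraic sets without any assumption of local
connectivity. The proof differentiates a relation near the unit circle and
establishes a dichotomy for each pair of terms. Either the ratio of their
derivatives is very large or very small at most points, or the pair defines a
local conjugacy at a repelling periodic point. In the second case we globalize
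the conjugacy on Inou's surface of branches, and Schwarz's lemma and a growth
estimate make it algebraic.
\end{abstract}

\tableofcontents

\section{Introduction and main results}\label{sec:intro}

\subsection{Algebraic relations among B\"ottcher functions}
Put $\E=\{w\in\C:|w|>1\}$. Let $f$ be a monic polynomial of degree $d\ge2$ whose
filled Julia set $K(f)$ is connected. Its \emph{B\"ottcher function} is the
conformal isomorphism $\Psi:\E\to\C\setminus K(f)$ with
\begin{equation}\label{eq:bottcher}
 \Psi(w^d)=f(\Psi(w)),\qquad \Psi(w)=w+O(1)\quad(w\to\infty).
\end{equation}
The polynomial is \emph{exceptional} if it is affinely conjugate to $z^d$ or to
a signed Chebyshev polynomial $\pm T_d$. By a theorem of Becker and
Bergweiler~\cite{BB}, $\Psi$ is an algebraic function exactly when $f$ is
exceptional. We call $f$ \emph{admissible} if it is monic of degree at least
two, has connected Julia set, and is not exceptional. Being monic is only a
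normalization. An iterate $f^r$ has the same B\"ottcher function as $f$, so
iterates of admissible polynomials are admissible.

The Ax--Lindemann--Weierstrass theorem for the exponential function~\cite{Ax}
says that the algebraic relations among exponentials of algebraic functions all
come from the functional equation of $\exp$. We prove the corresponding
statement for \eqref{eq:bottcher}.

Fix admissible polynomials $f_1,\dots,f_n$, with degrees $d_i$ and B\"ottcher
functions $\Psi_i$. Two nonconstant holomorphic functions $w_i,w_j$ from a
connected complex manifold to $\E$ are \emph{linked} if both of the following
hold.
\begin{enumerate}
\item[(L1)] $w_i^p=\zeta w_j^q$ for some integers $p,q\ge1$ and some root of
unity $\zeta$.
\item[(L2)] There are $r,s\ge1$ with $d_i^r=d_j^s$ such that
$(\Psi_i(w_i),\Psi_j(w_j))$ takes its values in an irreducible algebraic curve
that is preperiodic under $(f_i^r,f_j^s)$.
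\end{enumerate}
For example, $w$ and $w^d$ are linked when $f_i=f_j$ has degree $d$. A linked
pair gives an algebraic relation, and the main theorem says that there is no
other source of dependence.

\begin{theorem}[Ax--Lindemann--Weierstrass]\label{thm:main}
Let $w_1,\dots,w_n$ be nonconstant rational functions on an irreducible complex
algebraic variety $V$. Let $M$ be a nonempty connected open subset of the smooth
locus of $V$, in the classical topology, on which all $w_i$ are holomorphic with
values in $\E$. If no two of them are linked on $M$, then
\[
 \Psi_1(w_1),\ \dots,\ \Psi_n(w_n)
\]
are algebraically independent over $\C(V)$.
\end{theorem}

To state the geometric form, write $\Psi$ for the map that applies $\Psi_i$ to
the $i$th coordinate. A \emph{monomial curve} is a curve of the form
$\{(\zeta_1w^{p_1},\dots,\zeta_mw^{p_m}):w\in\C^*\}$, where the $\zeta_i$ are
roots of unity and the $p_i$ are positive integers.

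\begin{corollary}[Zariski closures and bialgebraic sets]\label{cor:closure}
Let $V\subset(\C^*)^n$ be an irreducible algebraic variety, and let
$M\subset\E^n$ be a nonempty connected open subset of its smooth locus. After a
permutation of the coordinates, $V$ is contained in a product
\[
 T=\{c\}\times T_1\times\dots\times T_r
\]
of a point and monomial curves, with the following properties.
\begin{enumerate}
\item[(a)] The part $|w|>1$ of $T_s$ is mapped by $\Psi$ into an irreducible
algebraic curve $Z_s$.
\item[(b)] The Zariski closure of $\Psi(M)$ is
$\{\Psi(c)\}\times Z_1\times\dots\times Z_r$. In particular, it has the same
dimension as $V$ if and only if $V=T$.
\item[(c)] If all $f_i$ equal $f$, then any two coordinates on $Z_s$ satisfy
$P(z_i)=Q(z_j)$, where $P$ and $Q$ are nonconstant polynomials commuting with an
iterate of $f$.
\end{enumerate}
\end{corollary}

Thus an algebraic set that contains $\Psi(M)$ also contains $\Psi(T\cap\E^n)$.
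In the usual terminology, the maximal algebraic subsets of the preimage of an
algebraic set are bialgebraic.

Both results follow from a statement at the unit circle in which the arguments
need not be algebraic.

\begin{theorem}[Independence at the boundary]\label{thm:boundary}
Let $R=\{\theta+\ii y:\theta\in I_0,\ 0<y<y_0\}$, where $I_0$ is a bounded open
interval. Let $h_1,\dots,h_n$ be holomorphic near $\overline R$, real with
positive derivative on $\overline{I_0}$, and such that $\Im h_i>0$ on $R$. Put
$w_i=e^{-\ii h_i}$ and $z_i=\Psi_i(w_i)$. If no two of the $w_i$ are linked, then
$1,z_1',\dots,z_n'$ are linearly independent over the ring of bounded holomorphic
functions on $R$.
\end{theorem}

\subsection{Relation to previous work}
The bialgebraic geometry of B\"ottcher coordinates was studied by
Saleh~\cite{Saleh}. That paper classifies the bialgebraic sets of a
non-exceptional polynomial whose Julia set is disconnected, or is connected and
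has a nondegenerate locally connected model. It also formulates analogues of the
Ax--Lindemann--Weierstrass and Ax--Schanuel statements and proves them for
disconnected Julia sets. Theorem~\ref{thm:main} gives the remaining, connected,
case of the first analogue, and Corollary~\ref{cor:closure} removes the
topological hypothesis from the classification. We use no result of
\cite{Saleh}. We do not prove the full Ax--Schanuel statement; see
Remark~\ref{rem:scope}.

For monomial arguments, independence results are due to Nguyen~\cite{Nguyen} and
to Medvedev--Nguyen--Scanlon~\cite{MNS}. There the functions satisfy a common
system of Mahler-type equations, so that the theory of invariant
varieties~\cite{MS} applies. Pakovich~\cite{Pakovich} treated pairs of Poincar\'e
functions. For general algebraic arguments no such system is available, and the
Zariski closure to be determined is not known in advance to be invariant. Local
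symmetries of Julia sets, which underlie the bialgebraic problem, are studied
in \cite{DFG,JX}.

Our rigidity step follows the scheme that Si~\cite{Si} used for centralisers of
nonlinearizable quadratic germs. One globalizes the graph of a local conjugacy by
Inou's construction~\cite{Inou}, identifies the resulting surface by applying
Schwarz's lemma at a retained fixed point, and bounds the growth of the two
projections. Here the retained point is repelling, as in Buff--Epstein~\cite{BE}
and Ji--Xie~\cite[Section~2]{JX}, and the B\"ottcher functions control one end of
the surface.

The treatment of $\log\Psi'$ as a sum of weakly dependent terms goes back to
Makarov~\cite{Makarov} and Przytycki--Urba\'nski--Zdunik~\cite{PUZ}. The passage
from zero variance to rigidity is modelled on Zdunik~\cite{Zdunik}, and
Corollary~\ref{cor:nondeg} is a form of her theorem. What we add is a dichotomy
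for a \emph{pair} of B\"ottcher functions related by an arbitrary analytic change
of parameter, and the reduction of relations in any number of variables to that
dichotomy.

\subsection{Outline of the proofs}
There are four steps.

\textbf{Step 1 (passage to the boundary).}
We restrict a relation to an algebraic curve and continue it until some $|w_i|$
reaches $1$. Differentiation then gives
\begin{equation}\label{eq:linear}
 c_0+\sum_i c_iz_i'=0
\end{equation}
with bounded holomorphic coefficients.

\textbf{Step 2 (globalization).}
Suppose that two arguments satisfy (L1) and that $\log(z_j'/z_i')$ is in the
Hardy space. Then the pair $(z_i,z_j)$ traces, up to iteration, the graph of a
local conjugacy at a repelling point. The globalized graph is $\C$ or $\C^*$, its
projections are rational, and the pair is linked.

\textbf{Step 3 (dispersion).}
For every pair that is not linked, $\log|z_j'/z_i'|$ is large in absolute value
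at most points and most scales. When $\log w_i$ and $\log w_j$ are related by an
affine map of rational slope and the degrees are multiplicatively dependent, this
follows from the Littlewood--Offord inequality. Otherwise it follows from an
energy estimate.

\textbf{Step 4 (domination).}
By Step 3 there are points at which one term of \eqref{eq:linear} exceeds the sum
of the others. This is a contradiction.

\subsection{Organization}
Section~\ref{sec:log} contains the estimates for $\log\Psi'$ and the definition
of dispersion. Section~\ref{sec:global} carries out Step 2, and
Section~\ref{sec:disp} carries out Step 3. Section~\ref{sec:main} completes the
proofs, gives an application to difference equations, and explains the role of
the hypotheses.

\section{The logarithm of the derivative}\label{sec:log}

We write $t=\theta+\ii y$ for a point of the upper half-plane $\HH$. Normalized
Lebesgue measure on $\R/2\pi\Z$ is denoted by $\PP$, and $\|\cdot\|_p$ is the
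corresponding norm. A $2\pi$-periodic holomorphic function $\Theta$ on $\HH$ that
tends to $0$ as $y\to\infty$ has an expansion
$\sum_{n\ge1}\wh\Theta(n)e^{\ii nt}$. We put $\wh\Theta(x)=0$ when $x$ is not an
integer, and we write $\Theta\in H^2$ when the coefficients are square summable.

\subsection{The functional equation and its error term}
Let $f$ be monic of degree $d\ge2$ with connected Julia set. In this subsection
it may be exceptional. Define
\[
 B(t)=\log\Psi'(e^{-\ii t}),\qquad
 F(t)=\sum_{f'(c)=0}\log\bigl(e^{\ii t}(\Psi(e^{-\ii t})-c)\bigr).
\]
The critical points are counted with multiplicity, and every logarithm is the
branch tending to $0$ as $y\to\infty$. These branches exist and are periodic,
because $\Psi$ is univalent and omits the critical points.

\begin{lemma}[Basic estimates]\label{lem:basic}
We have
\begin{equation}\label{eq:basic}
 |B'(t)|\le\frac Cy,\qquad B(t)=B(dt)-F(t),\qquad
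 \sum_{n\ge1}n^{1/2}|\wh F(n)|^2<\infty .
\end{equation}
Consequently, for real $\tau$ and $y>0$,
\begin{equation}\label{eq:holder}
 \|F(\cdot+\tau)-F\|_2\le C|\tau|^{1/4},\qquad
 \|yF'(\cdot+\ii y)\|_2\le Cy^{1/4},
\end{equation}
and the limit
\begin{equation}\label{eq:A}
 A(m)=\lim_{k\to\infty}\wh B(md^k)
\end{equation}
exists for every $m\ge1$.
\end{lemma}
\begin{proof}
The bound on $B'$ is Koebe's distortion theorem~\cite{Pom}. The identity follows
by differentiating \eqref{eq:bottcher} and using $f'(z)=d\prod_c(z-c)$.

Let $c$ be a critical point. The exponential of
$\ell(t)=\log(\Psi(e^{-\ii t})-c)$ is injective on $\{0\le\theta<2\pi\}$. By
Koebe's theorems, the distance from $\Psi(e^{-\ii t})$ to $K(f)$ is at least
$y^C/C$ for $y\le1$. Hence, on the rectangle $0\le\theta<2\pi$, $1/N\le y\le1$,
the function $\Re\ell$ ranges over an interval of length $O(\log N)$. The image
of this rectangle under $\ell$ therefore has area $O(\log N)$. Summing over $c$,
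we see that the integral of $|F'|^2$ over the rectangle is $O(\log N)$.
Parseval's formula now gives
\[
 \sum_{n\le N}n|\wh F(n)|^2\le C\log N\qquad(N\ge2),
\]
and summation over dyadic blocks proves the last part of \eqref{eq:basic}.

The bounds \eqref{eq:holder} follow from $|e^{\ii x}-1|^2\le C|x|^{1/2}$ and,
for $x>0$, from $x^2e^{-2x}\le Cx^{1/2}$. Finally,
$\wh B(nd)=\wh B(n)-\wh F(nd)$ and $|\wh F(n)|\le Cn^{-1/4}$, so the sequence in
\eqref{eq:A} is Cauchy.
\end{proof}

\subsection{Dispersion}
Let $I$ be a compact interval, and let $u(\theta+\ii y)$ be a continuous real
function defined for $\theta\in I$ and $0<y\le2^{-n_0}$. We say that $u$
\emph{disperses} on $I$ if, for every $K>0$,
\[
 \lim_{N\to\infty}\frac1N\sum_{n=n_0}^N
 \bigl|\{\theta\in I:|u(\theta+\ii2^{-n})|\le K\}\bigr|=0 .
\]
This property is unaffected by adding a bounded function to $u$ or by changing
its sign.

\begin{lemma}[Change of coordinate]\label{lem:change}
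Let $h$ be real analytic near $I$ with $h'>0$. Suppose that $|\nabla u|\le C/y$
above a neighbourhood of $h(I)$ and that $u$ disperses on $h(I)$. Then $u\circ h$
disperses on $I$.
\end{lemma}
\begin{proof}
Since $h(\theta+\ii y)=h(\theta)+\ii h'(\theta)y+O(y^2)$, the gradient bound gives
$u(h(\theta+\ii y))=u(h(\theta)+\ii y)+O(1)$. Moreover, $h$ is bi-Lipschitz on $I$.
\end{proof}

\section{Globalization and the algebraic alternative}\label{sec:global}

In this section $g_1,g_2$ are monic polynomials of the same degree $D\ge2$ with
connected Julia sets. They are allowed to be exceptional. Let $\Psi_j,B_j,F_j$
be the functions associated with $g_j$. Given positive integers $p_1,p_2$ and a
real number $b$, put
\begin{equation}\label{eq:pair}
\begin{gathered}
 \psi_1(t)=\Psi_1(e^{-\ii p_1t}),\qquad
 \psi_2(t)=\Psi_2(e^{-\ii(p_2t+b)}),\\
 \Theta(t)=B_2(p_2t+b)-B_1(p_1t).
\end{gathered}
\end{equation}
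These functions are $2\pi$-periodic, and
\begin{equation}\label{eq:ratio}
 \rho(t):=\frac{\psi_2'(t)}{\psi_1'(t)}
 =\mathrm{const}\cdot e^{\ii(p_1-p_2)t}e^{\Theta(t)} .
\end{equation}

\begin{proposition}[The algebraic alternative]\label{prop:algebraic}
Suppose that $(D-1)b\in2\pi\Z$ and that $\wh\Theta(nD^k)\to0$ as $k\to\infty$ for
every $n\ge1$. Then $(\psi_1,\psi_2)$ takes its values in an irreducible algebraic
curve that is invariant under $(g_1,g_2)$.
\end{proposition}

We assume these hypotheses until the proposition is proved. The first of them
gives
\begin{equation}\label{eq:semi}
 \psi_j(Dt)=g_j(\psi_j(t))\qquad(j=1,2).
\end{equation}

\subsection{A local conjugacy at a repelling point}

\begin{lemma}[Square summability]\label{lem:H2}
The function $\Theta$ is in $H^2$. Hence $\|y\Theta'(\cdot+\ii y)\|_2\to0$ as
$y\to0$.
\end{lemma}
\begin{proof}
By \eqref{eq:basic}, $\Theta(t)=\Theta(Dt)-E(t)$, where
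$E(t)=F_2(p_2t+b)-F_1(p_1t)$ satisfies $\sum n^{1/2}|\wh E(n)|^2<\infty$. Thus
$\wh\Theta(n)=\wh\Theta(nD)+\wh E(nD)$. Iterating and using the second hypothesis,
we get
\[
 \wh\Theta(n)=\sum_{k\ge1}\wh E(nD^k).
\]
The $k$th term has $\ell^2$-norm $O(D^{-k/4})$ as a function of $n$, so
$\Theta\in H^2$. The second assertion follows from Parseval's formula and
dominated convergence.
\end{proof}

The next lemma is the standard count of inverse branches, as in
Lyubich~\cite{Lyubich}.

\begin{lemma}[Inverse branches]\label{lem:branches}
Let $g$ be a polynomial of degree $D\ge2$, let $\alpha\in\C$ lie in no forward
critical orbit, and let $\varepsilon>0$. There is a disc $\Delta$ centred at
$\alpha$ such that, for every $k$, at least $(1-\varepsilon)D^k$ components of
$g^{-k}(\Delta)$ are mapped univalently onto $\Delta$ by $g^k$.
\end{lemma}
\begin{proof}
Choose $l$ with $D^{1-l}<\varepsilon$, and choose $\Delta$ without critical values
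of $g^l$. The number $N_k$ of univalent components equals $D^k$ for $k\le l$. At
most $D-1$ of these components contain a critical value of $g$, so
$N_{k+1}\ge D(N_k-(D-1))$. Therefore
$N_k/D^k\ge1-\sum_{j\ge l}(D-1)D^{-j}=1-D^{1-l}$.
\end{proof}

Every periodic external ray lands at a repelling or parabolic periodic point, and
only finitely many rays land at each such point
\cite[Theorem~18.10 and Lemma~18.12]{Milnor}. Only finitely many periodic points
are parabolic or belong to a critical orbit. We can therefore choose
$\theta_0\in\R/2\pi\Z$, periodic under multiplication by $D$, such that both rays
$y\mapsto\psi_j(\theta_0+\ii y)$ land at repelling periodic points $\alpha_j$
outside the critical orbits.

Replace $g_1,g_2$ by a common iterate, $D$ by the corresponding power, and $t$ by
$t+\theta_0$. Equations \eqref{eq:ratio} and \eqref{eq:semi} and the conclusion of
Lemma~\ref{lem:H2} remain valid. Now $\alpha_j$ is a fixed point of $g_j$, with
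multiplier $\lambda_j$, and
\[
 \psi_j(\ii y)\to\alpha_j\quad(y\to0),\qquad |\lambda_j|>1 .
\]

\begin{lemma}[The local conjugacy]\label{lem:conjugacy}
There is a biholomorphic germ $h$ with $h(\alpha_1)=\alpha_2$ and
$h\circ g_1=g_2\circ h$ such that $\psi_2(\ii y)=h(\psi_1(\ii y))$ for all small
$y>0$.
\end{lemma}
\begin{proof}
We first show that $\rho(\ii y)$ has a finite nonzero limit. Apply
Lemma~\ref{lem:branches} to $g_j$ and $\alpha_j$ with
$\varepsilon=1/(4p_1+4p_2)$, and call the discs $\Delta_j$. Choose $y_1$ such that
$\psi_j(\ii y)$ lies in the concentric disc of half the radius whenever
$0<y\le y_1$.

For $0\le\nu<D^k$ write $t_\nu=(t+2\pi\nu)/D^k$. Then
$g_j^k(\psi_j(t_\nu))=\psi_j(t)$, and the map $\nu\mapsto\psi_j(t_\nu)$ is at most
$p_j$-to-one. Take $t=\ii y_1$. It follows that, for at least three quarters of
the indices $\nu$, both points $\psi_j(t_\nu)$ lie in univalent components. For
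such an index, lifting the rays gives univalent inverse branches $\chi_j$ of
$g_j^k$ on $\Delta_j$ with
\[
 \chi_j(\psi_j(t))=\psi_j(t_\nu)\qquad(t=\ii y,\ 0<y\le y_1).
\]
Differentiating the two identities and dividing, we obtain
\begin{equation}\label{eq:transport}
 \rho(t)=\rho(t_\nu)\,\frac{\chi_1'(\psi_1(t))}{\chi_2'(\psi_2(t))}.
\end{equation}

Fix $t=\ii y$ and $\tilde t=\ii\tilde y$ with $0<\tilde y<y\le y_1$. The rectangles
\[
 W_\nu=\{\xi:\ |D^k\Re\xi-2\pi\nu|<\pi,\ \ \tilde y/2<D^k\Im\xi<2y\}
\]
are disjoint. By the mean value inequality and scaling,
$|\Theta(t_\nu)-\Theta(\tilde t_\nu)|^2\le C\iint_{W_\nu}|\Theta'|^2$, where $C$
depends on $y,\tilde y$ but not on $k,\nu$. Lemma~\ref{lem:H2} therefore yields
\[
 D^{-k}\sum_{\nu}|\Theta(t_\nu)-\Theta(\tilde t_\nu)|^2\longrightarrow0
 \qquad(k\to\infty).
\]
So we can select indices $\nu=\nu(k)$ for which \eqref{eq:transport} holds and
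$\rho(t_\nu)/\rho(\tilde t_\nu)\to1$. By Koebe's theorem,
$\chi_j'(z)/\chi_j'(\alpha_j)=\exp O(|z-\alpha_j|)$ on the half-size disc,
uniformly in the branch. Letting $k\to\infty$ in \eqref{eq:transport}, we find
\[
 \frac{\rho(t)}{\rho(\tilde t)}
 =\exp O\Bigl(\sum_{j=1,2}\bigl(|\psi_j(t)-\alpha_j|
   +|\psi_j(\tilde t)-\alpha_j|\bigr)\Bigr),
\]
with an implied constant independent of $t$ and $\tilde t$. Hence
$\rho(\ii y)\to\rho_0\in\C^*$.

Let $\kappa_j$ be the Koenigs coordinate at $\alpha_j$, so that
$\kappa_j\circ g_j=\lambda_j\kappa_j$ and $\kappa_j'(\alpha_j)=1$. For small $y$,
the functions $k_j(y)=\kappa_j(\psi_j(\ii y))$ satisfy $k_j(Dy)=\lambda_jk_j(y)$.
The quotient $k_2'/k_1'$ tends to $\rho_0$, and it is multiplied by
$\lambda_2/\lambda_1$ when $y$ is multiplied by $D$. Thus $\lambda_1=\lambda_2$ and
the quotient is constant. Since $k_j(y)\to0$, we get $k_2=\rho_0k_1$. We may take
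$h=\kappa_2^{-1}\circ(\rho_0\kappa_1)$.
\end{proof}

\subsection{The surface of branches and its uniformization}
We use the construction of Inou~\cite[Theorem~2]{Inou}, in the form given for
polynomials in \cite[Section~2.2]{Si}. A \emph{branch} is an irreducible germ of an
analytic curve in $\C^2$, together with its base point.

\begin{theorem}[Inou's globalization]\label{thm:inou}
Let $g_1,g_2$ be nonconstant polynomials and let $h$ be a nonconstant holomorphic
function on a connected open set $U\subset\C$. Suppose that $g_1(U')\subset U$ and
$h\circ g_1=g_2\circ h$ on a nonempty open set $U'\subset U$. Let $X$ be the set of
image branches of the maps $(g_1^k,g_2^k\circ h)$, $k\ge0$, at the points of $U$.

Then $X$ is a connected Riemann surface. The base point map
$\pi=(\phi_1,\phi_2):X\to\C^2$ is holomorphic, and near each $x\in X$ it is an
injective parametrization of the branch $x$. There are an open embedding
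$\iota:U\to X$ and a holomorphic map $G:X\to X$ such that
\[
 \pi\circ\iota=(\id,h),\qquad G\circ\iota=\iota\circ g_1\ \text{ on }U',\qquad
 \phi_j\circ G=g_j\circ\phi_j .
\]
Every fibre of $G$ has at most $\deg g_1\deg g_2$ points.
\end{theorem}

If $\gamma$ is a nonconstant holomorphic map from a plane domain to $X$, then
$\gamma$ is open, and so $\gamma(t)$ is the image branch of $\pi\circ\gamma$ at $t$.
In particular,
\begin{equation}\label{eq:unique}
 \gamma\ \text{ is determined by }\ \pi\circ\gamma .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:algebraic}]
Apply Theorem~\ref{thm:inou} to the germ $h$ of Lemma~\ref{lem:conjugacy}, with
$U'\subset U$ small discs centred at $\alpha_1$.

\emph{The surface.} The point $\iota(\alpha_1)$ is fixed by $G$ and has multiplier
$\lambda_1$. By Schwarz's lemma, a self-map of a hyperbolic surface has no
repelling fixed point, so $X$ is not hyperbolic. It is not compact either, since
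$\phi_1$ is a nonconstant holomorphic function. We may therefore identify $X$ with
$\C$ or $\C^*$.

\emph{The lift.} By Lindel\"of's theorem, $\psi_1(t)\to\alpha_1$ as $t\to0$
nontangentially. By the identity theorem, $\psi_2=h\circ\psi_1$ near $0$ in each
Stolz angle. For $t\in\HH$ put
\[
 \widetilde\psi(t)=G^k\bigl(\iota(\psi_1(D^{-k}t))\bigr),\qquad k\text{ large}.
\]
By \eqref{eq:semi}, this does not depend on $k$. It defines a holomorphic map
$\widetilde\psi:\HH\to X$ with
\[
 \pi\circ\widetilde\psi=(\psi_1,\psi_2),\qquad
 \widetilde\psi(Dt)=G(\widetilde\psi(t)).
\]
By \eqref{eq:unique}, $\widetilde\psi$ is $2\pi$-periodic. So
$\widetilde\psi(t)=\gamma(e^{-\ii t})$ for a holomorphic map $\gamma:\E\to X$, and
$\gamma(w^D)=G(\gamma(w))$.

\emph{The first end.} As $w\to\infty$, both functions $\phi_j(\gamma(w))$ tend to
infinity. Thus $\gamma(w)$ leaves every compact subset of $X$, and by
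connectedness it tends to one puncture of $X$. After an inversion we may assume
that this puncture is $\infty$. Then $\gamma$ has a pole at $\infty$ and is open
there, so $\phi_j(x)\to\infty$ as $x\to\infty$. If $X=\C$, it follows that
$\phi_1$ and $\phi_2$ are polynomials.

\emph{The second end.} Suppose that $X=\C^*$. The fibres of $G$ are finite, so
Picard's theorem shows that $G$ is rational, and hence a monomial. Comparing pole
orders in $\gamma(w^D)=G(\gamma(w))$ shows that the exponent is $D$. After a linear
change of coordinate, $G(x)=x^D$. Choose $C\ge1$ with
$|g_j(z)|\le C\max(1,|z|)^D$, and put
\[
 m(r)=C\max\Bigl(1,\ \max_{|x|=r}|\phi_j(x)|\Bigr).
\]
The equation $\phi_j(x^D)=g_j(\phi_j(x))$ gives $m(r^D)\le m(r)^D$. Iterating from
the interval $[2^{-D},2^{-1}]$, we obtain $m(r)\le r^{-C'}$ for $r\le1/2$. So
$\phi_j$ has at most a pole at $0$, and it is a Laurent polynomial.

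In both cases $\pi(X)$ lies in an algebraic curve. The Zariski closure of
$(\psi_1,\psi_2)(\HH)$ is therefore an irreducible curve. It is invariant under the
original pair $(g_1,g_2)$ by \eqref{eq:semi}.
\end{proof}

\begin{corollary}[Nondegeneracy]\label{cor:nondeg}
If $f$ is admissible, then $A(m)\ne0$ for some $m\ge1$.
\end{corollary}
\begin{proof}
Take $g_1(z)=z^d$, $g_2=f$, $p_1=p_2=1$ and $b=0$. Then $B_1=0$ and $\Theta=B$. If
all the limits \eqref{eq:A} vanished, Proposition~\ref{prop:algebraic} would make
$\Psi$ algebraic, contrary to \cite{BB}.
\end{proof}

\section{Dispersion of the derivative ratios}\label{sec:disp}

\subsection{Commensurable parameters}
We return to the notation \eqref{eq:pair}, now with an arbitrary real number $b$.
The next two propositions cover complementary cases.

\begin{proposition}[Vanishing coefficients]\label{prop:vanishing}
Suppose that $g_2$ is admissible and that $\wh\Theta(nD^k)\to0$ for every $n\ge1$.
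Then the functions $e^{-\ii p_1t}$ and $e^{-\ii(p_2t+b)}$ satisfy \textup{(L1)} and
\textup{(L2)} for the polynomials $g_1,g_2$.
\end{proposition}
\begin{proof}
By Corollary~\ref{cor:nondeg} there is an $m$ such that $\wh B_2(mD^k)$ has a
nonzero limit. We have
\[
 \wh\Theta(mp_2D^k)=\wh B_2(mD^k)\,e^{\ii mD^kb}-\wh B_1(mp_2D^k/p_1).
\]
The argument of $\wh B_1$ is either never an integer or is an integer for all
large $k$. In both cases the last term converges, by Lemma~\ref{lem:basic}. Hence
$e^{\ii mD^kb}$ converges. This sequence is an orbit of $z\mapsto z^D$ on the unit
circle, and its limit is a repelling fixed point. It is therefore eventually
constant, so $e^{\ii b}$ is a root of unity. This proves (L1).

The number $b$ is now preperiodic under multiplication by $D$ modulo $2\pi$. After
replacing $g_1,g_2$ by a common iterate, we may assume that $b^*=Db$ satisfies
$(D-1)b^*\in2\pi\Z$. Define $\psi_j^*$ and $\Theta^*$ by \eqref{eq:pair} with $b^*$
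in place of $b$. By \eqref{eq:basic}, $\Theta(t)-\Theta^*(Dt)$ is in $H^2$, so
$\wh{\Theta^*}(nD^k)\to0$ for all $n$. By Proposition~\ref{prop:algebraic},
$(\psi_1^*,\psi_2^*)$ takes its values in an invariant curve. Since
$g_j(\psi_j(t))=\psi_j^*(Dt)$, the pair $(\psi_1,\psi_2)$ takes its values in an
irreducible component of the preimage of that curve. This proves (L2).
\end{proof}

We need the Littlewood--Offord inequality of Erd\H os~\cite{Erdos}. If at least $L$
of the real numbers $x_1,\dots,x_N$ have modulus at least $c>0$, then the
proportion of $\epsilon\in\{0,1\}^N$ for which $\sum\epsilon_ix_i$ lies in a given
interval of length $\ell$ is at most
\begin{equation}\label{eq:LO}
 C(1+\ell/c)\,L^{-1/2},
\end{equation}
where $C$ is an absolute constant.

\begin{proposition}[Nonvanishing coefficients]\label{prop:nonvanishing}
Suppose that $\wh\Theta(nD^k)\not\to0$ for some $n\ge1$. Put
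$u_y(\theta)=\Re\Theta(\theta+\ii y)$. Then, for every $K>0$,
\[
 \PP(|u_y|\le K)\longrightarrow0\qquad(y\to0).
\]
In particular, $\Re\Theta$ disperses on every compact interval.
\end{proposition}
\begin{proof}
We may assume that $D\nmid n$. Put $\tau_k=2\pi/D^k$.

\emph{Increments.} Let $E_j(t)=F_2(p_2t+D^jb)-F_1(p_1t)$. By \eqref{eq:basic}, the
function $\Theta(t)+\sum_{j<k}E_j(D^jt)$ has period $\tau_k$. Hence
\[
 \Theta(t+\tau_k)-\Theta(t)
 =-\sum_{j=0}^{k-1}\bigl(E_j(D^jt+2\pi D^{j-k})-E_j(D^jt)\bigr).
\]
By \eqref{eq:holder}, the right side is bounded in $H^2$ independently of $k$. So
there are real functions $\delta_k$ with
\begin{equation}\label{eq:increment}
 u_y(\cdot+\tau_k)-u_y\longrightarrow\delta_k\ \text{ in }L^2\quad(y\to0),
 \qquad \|\delta_k\|_2\le C .
\end{equation}
The Fourier coefficient of $\delta_k$ at $nD^{k-1}$ is
$\frac12\wh\Theta(nD^{k-1})(e^{2\pi\ii n/D}-1)$. Thus $\|\delta_k\|_1\ge c>0$ for all
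$k$ in an infinite set $\mathcal K$. The Cauchy--Schwarz inequality then gives
$\PP(|\delta_k|\ge c/2)\ge(c/2C)^2$. So the functions $q_k=\min(1,|\delta_k|)$ satisfy
\[
 \int q_k\,d\PP\ge c_1\qquad(k\in\mathcal K)
\]
for some $c_1\in(0,1)$.

\emph{Asymptotic independence.} By \eqref{eq:increment},
\[
 \delta_k(\cdot+\tau_l)-\delta_k=\delta_l(\cdot+\tau_k)-\delta_l .
\]
For fixed $l$, the right side tends to $0$ in $L^2$ as $k\to\infty$. Hence
$\|q_k(\cdot+\tau_l)-q_k\|_2\to0$ for each $l$. It follows that every Fourier
coefficient of $q_k$ of nonzero index tends to $0$. That is,
$q_k-\int q_k\,d\PP\to0$ weakly in $L^2$.

Fix $N$. Using this fact and the continuity of translations in $L^1$, choose
$k_1<\dots<k_N$ in $\mathcal K$ successively so that
\begin{align}
 |\operatorname{Cov}(q_{k_i},q_{k_j})|&\le N^{-1}&&(i\ne j),\label{eq:cov}\\
 \|\delta_{k_i}(\cdot+s)-\delta_{k_i}\|_1&\le N^{-2}
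 &&(i<N,\ \ 0\le s\le2\tau_{k_{i+1}}).\label{eq:shift}
\end{align}
By \eqref{eq:cov}, $\sum_iq_{k_i}$ has variance at most $2N$. By Chebyshev's
inequality, $\sum_iq_{k_i}\ge c_1N/2$ on a set $S$ with $\PP(S)\ge1-8/(c_1^2N)$. For
each $\theta\in S$, at least $c_1N/4$ indices satisfy
$|\delta_{k_i}(\theta)|\ge c_1/4$.

\emph{Averaging over translations.} For $\epsilon\in\{0,1\}^N$ put
$s_\epsilon=\sum_i\epsilon_i\tau_{k_i}$. By telescoping and \eqref{eq:increment},
\[
 u_y(\cdot+s_\epsilon)-u_y\longrightarrow
 \sum_i\epsilon_i\,\delta_{k_i}\Bigl(\cdot+\sum_{j>i}\epsilon_j\tau_{k_j}\Bigr)
 \qquad(y\to0)
\]
in $L^1$. By \eqref{eq:shift}, this limit is within $1/N$ of
$\sum_i\epsilon_i\delta_{k_i}$ in $L^1$. Since $\PP$ is invariant under translation,
Markov's inequality gives
\[
 \PP(|u_y|\le K)\le
 2^{-N}\sum_\epsilon\PP\Bigl(\Bigl|u_y+\sum_i\epsilon_i\delta_{k_i}\Bigr|\le K+1\Bigr)
 +\frac1N+o(1).
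\]
Apply \eqref{eq:LO} at each fixed $\theta\in S$. This yields
\[
 \limsup_{y\to0}\PP(|u_y|\le K)\le C(K,c_1)\,N^{-1/2}.
\]
Since $N$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Incommensurable parameters}
The following lemma is an analytic form of the familiar bound on the local time of
a martingale. It says that $u$ has little energy in the region where it is bounded.

\begin{lemma}[Weighted energy]\label{lem:energy}
Let $I'$ be a compact interval. Let $u$ be harmonic, with $|\nabla u|\le C/y$, above
a neighbourhood of $I'$ for $0<y\le y_1$. If $2^{1-n_0}\le y_1$, then
\[
 \sum_{n=n_0}^N2^{-n}\iint_{I'\times[2^{-n},2^{1-n}]}
 \frac{|\nabla u|^2}{(1+u^2)^{3/2}}\,d\theta\,dy=O(\sqrt N).
\]
\end{lemma}
\begin{proof}
Let $\chi(\theta)\ge0$ be a smooth cutoff that equals $1$ on $I'$ and is supported in
the given neighbourhood. Let $v$ be either $u^2$ or $(1+u^2)^{1/2}$, and put
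$m(y)=\int\chi v\,d\theta$. Then $m''=\int\chi\,\Delta v\,d\theta-\int\chi''v\,d\theta$.
The last integral is $O(1+\log^2y)$, which is integrable at $y=0$. Multiplying by
$y-\varepsilon$ and integrating, we get
\begin{equation}\label{eq:green}
 m(\varepsilon)=\int_\varepsilon^{y_1}(y-\varepsilon)\int\chi\,\Delta v\,d\theta\,dy+O(1).
\end{equation}
For $v=u^2$ we have $\Delta v\le2C^2/y^2$, so the integral of $\chi u^2$ at height
$\varepsilon$ is $O(\log(1/\varepsilon))$. For $v=(1+u^2)^{1/2}$, the Cauchy--Schwarz
inequality then gives $m(\varepsilon)=O(\sqrt{\log(1/\varepsilon)})$. In this case
$\Delta v=|\nabla u|^2(1+u^2)^{-3/2}$, and the lemma follows from \eqref{eq:green} with
$\varepsilon=2^{-N-1}$.
\end{proof}

\begin{proposition}[Incommensurable pairs]\label{prop:incomm}
Let $f_1,f_2$ be admissible, with degrees $d_j$ and associated functions $B_j,F_j$.
Let $h$ be real analytic near a compact interval $I$, with $h'>0$. Suppose that
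$d_1$ and $d_2$ are multiplicatively independent, or that $h'$ is not a rational
constant. Then $u=\Re(B_1-B_2\circ h)$ disperses on $I$.
\end{proposition}
\begin{proof}
If the degrees are multiplicatively dependent, we pass to iterates and assume that
$d_1=d_2$. Put $\Phi=B_1-B_2\circ h$ and $y_n=2^{-n}$, and fix a slightly larger
interval $I'$ that contains $I$ in its interior. By \eqref{eq:basic},
$|\nabla u|=|\Phi'|\le C/y$. Choose $m$ such that the limit $A(m)$ of $f_1$ is
nonzero, and put $c=e^{-2d_1}|A(m)|/4$.

We shall choose, in this order, a small number $\eta$, an integer $P$, a small number
$\varepsilon$ and a large number $\Lambda$. Then we let $n\to\infty$. We will show that
most of the windows
\[
 Q(\theta,n)=\theta+y_n\bigl([0,\Lambda]+\ii[1,2]\bigr),\qquad\theta\in I,
\]
carry a definite amount of energy.

\emph{The periodic part.} Define $k=k(n)$ and $l=l(n)$ by
\[
 \eta_1:=d_1^ky_n\in(\eta,d_1\eta],\qquad \eta_2:=d_2^ly_n\in(\eta,d_2\eta].
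\]
By \eqref{eq:basic}, $\Phi=\Phi_0-\Phi_1$, where
\[
 \Phi_0(t)=B_1(d_1^kt)-B_2(d_2^lh(t)),\qquad
 \Phi_1(t)=\sum_{j<k}F_1(d_1^jt)-\sum_{j<l}F_2(d_2^jh(t)).
\]
We estimate $\Phi_1$ by \eqref{eq:holder}, summing a geometric series and using the
conformal invariance of the Dirichlet integral for the second sum. The result is
\[
 \iint_{I'\times[y_n,2y_n]}|\Phi_1'|^2\le C\eta^{1/2}/y_n,
\]
where $C$ is independent of $\eta$ and $n$. For large $n$, Fubini's theorem gives
$\int_I\iint_{Q(\theta,n)}|\Phi_1'|^2\,d\theta\le C\Lambda\eta^{1/2}$. Hence
\begin{equation}\label{eq:error}
 \iint_{Q(\theta,n)}|\Phi_1'|^2\le c^2\Lambda/4
\end{equation}
outside a set of $\theta$ of measure at most $C\eta^{1/2}$. The constant here is also
independent of $\Lambda$.

\emph{One frequency survives.} Write $t=\theta+y_n\xi$ and $a=h'(\theta)$. As
$n\to\infty$ we have, uniformly for $\theta\in I$ and $\xi\in[0,\Lambda]+\ii[1,2]$,
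\begin{equation}\label{eq:expansion}
\begin{split}
 \partial_\xi\Phi_0={}&\sum_{\nu\ge1}\ii\nu\eta_1\wh B_1(\nu)\,
   e^{\ii\nu d_1^k\theta}\,e^{\ii\nu\eta_1\xi}\\
 &-\sum_{\nu\ge1}\ii\nu a\eta_2\wh B_2(\nu)\,
   e^{\ii\nu d_2^lh(\theta)}\,e^{\ii\nu a\eta_2\xi}+o(1).
\end{split}
\end{equation}
Let $\nu_0=md_1^j$ be the index with $1\le\nu_0\eta_1<d_1$. If $\eta$ is small, then $j$
is large and $|\wh B_1(\nu_0)|\ge|A(m)|/2$. The term $\nu_0$ of the first series then
has modulus at least $2c$. For fixed $\eta$, both series converge absolutely and
uniformly in all the parameters. Choose $P>d_1/\eta$ such that the terms with $\nu>P$
have total modulus less than $c/3$.

Call the pair $(\theta,n)$ \emph{resonant} if
\[
 \Bigl|\frac{a\eta_2}{\eta_1}-\frac{\nu'}{\nu}\Bigr|<\varepsilon
 \qquad\text{for some }1\le\nu,\nu'\le P .
\]
Suppose that it is not resonant. Then every other frequency in \eqref{eq:expansion}
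with $\nu\le P$ differs from $\nu_0\eta_1$ by at least $\varepsilon\eta$. Multiply
\eqref{eq:expansion} by $e^{-\ii\nu_0\eta_1\Re\xi}$ and average over
$\Re\xi\in[0,\Lambda]$. If $\Lambda$ is large in terms of $\eta,P,\varepsilon$, those other
terms contribute less than $c/3$. For large $n$, so does the term $o(1)$. The average
therefore has modulus at least $c$ for each value of $\Im\xi$, and the Cauchy--Schwarz
inequality gives $\iint_{Q(\theta,n)}|\Phi_0'|^2\ge c^2\Lambda$. If \eqref{eq:error} also
holds, then
\begin{equation}\label{eq:lower}
 \iint_{Q(\theta,n)}|\nabla u|^2\ge c^2\Lambda/4 .
\end{equation}

\emph{Resonances are rare.} Put
\[
 r(\varepsilon)=\limsup_{N\to\infty}\frac1N\sum_{n\le N}
 \bigl|\{\theta\in I:(\theta,n)\text{ is resonant}\}\bigr| .
\]
We claim that $r(\varepsilon)\to0$ as $\varepsilon\to0$. If $d_1=d_2$, then
$a\eta_2/\eta_1=h'(\theta)$. The function $h'$ is analytic and is not a rational constant,
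so it is irrational almost everywhere. This proves the claim in that case.

If the degrees are multiplicatively independent, fix $\theta$. We have
$a\eta_2/\eta_1=ad_2^l/d_1^k$. So resonance confines $k\log d_1$, modulo $\log d_2$, to at
most $P^2$ intervals of length $O_P(\varepsilon)$. By Weyl's equidistribution theorem, these
$k$ have density $O_P(\varepsilon)$. Moreover $k(n)\le n$, and each value of $k$ comes from
a bounded number of $n$. The claim now follows from Fatou's lemma.

\emph{Conclusion.} Fix $K$. Let $S_n$ be the set of $\theta\in I$ for which
\eqref{eq:lower} holds and $|u(\theta+\ii y_n)|\le K$. For such $\theta$, the gradient bound
gives $|u|\le K+C(\Lambda+1)$ on $Q(\theta,n)$. So the integral of
$|\nabla u|^2(1+u^2)^{-3/2}$ over $Q(\theta,n)$ is at least a positive constant independent
of $\theta$ and $n$. Integrating over $S_n$ and applying Lemma~\ref{lem:energy}, we obtain
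$\sum_{n\le N}|S_n|=O(\sqrt N)$. Consequently
\[
 \limsup_{N\to\infty}\frac1N\sum_{n\le N}
 \bigl|\{\theta\in I:|u(\theta+\ii y_n)|\le K\}\bigr|
 \le C\eta^{1/2}+r(\varepsilon).
\]
Let $\varepsilon\to0$, and then let $\eta\to0$.
\end{proof}

\begin{remark}[Why two arguments are needed]\label{rem:liouville}
Take $g_1=g_2$, $p_1=p_2=1$ and $b=2\pi\sum_jD^{-j!}$. For each $n$, the coefficients
$\wh\Theta(nD^k)=\wh B_1(nD^k)(e^{\ii nD^kb}-1)$ tend to $0$ along a set of integers $k$ of
density one. The two functions look linked at most scales, so the energy argument does
not apply. Proposition~\ref{prop:nonvanishing} needs only infinitely many scales at which
they differ.
\end{remark}

\section{The main theorem and its consequences}\label{sec:main}

\subsection{Independence at the boundary}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
Fix a compact interval $I\subset I_0$ of positive length, and put $z_0'=1$. We first show
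that $\log|z_j'/z_i'|$ disperses on $I$ whenever $0\le i<j\le n$. For $j\ge1$ and small
$y$, the chain rule gives
\[
 \log|z_j'|=\Re B_j\circ h_j+O(1).
\]

If $i=0$, apply Proposition~\ref{prop:nonvanishing} with $g_1(z)=z^{d_j}$, $g_2=f_j$,
$p_1=p_2=1$ and $b=0$. Then $\Theta=B_j$, and the hypothesis holds by
Corollary~\ref{cor:nondeg}. Lemma~\ref{lem:change} gives the assertion.

If $i\ge1$, put $h=h_j\circ h_i^{-1}$. Proposition~\ref{prop:incomm} and
Lemma~\ref{lem:change} give the assertion, unless $d_i^r=d_j^s$ for some $r,s\ge1$ and
$h(x)=(p_2/p_1)x+b$ with positive integers $p_1,p_2$ and real $b$. In this last case take
$g_1=f_i^r$ and $g_2=f_j^s$ in \eqref{eq:pair}. Then
\[
 \log|z_j'/z_i'|=\Re\Theta\circ(h_i/p_1)+O(1).
\]
Since $w_i$ and $w_j$ are not linked, Proposition~\ref{prop:vanishing} shows that
$\wh\Theta(mD^k)\not\to0$ for some $m$. Proposition~\ref{prop:nonvanishing} and
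Lemma~\ref{lem:change} again give the assertion.

Now suppose that $\sum_{i=0}^nc_iz_i'=0$ with bounded holomorphic $c_i$, and that the set
$\mathcal I=\{i:c_i\not\equiv0\}$ is nonempty. By the theorems of Fatou and of F.~and
M.~Riesz, each $c_i$ with $i\in\mathcal I$ has a nonzero vertical limit at almost every
point of $I$. So there are $L>1$ and a set $S\subset I$ of positive measure such that
\[
 L^{-1}\le|c_i(\theta+\ii y)|\le L\qquad(i\in\mathcal I,\ \theta\in S,\ 0<y<L^{-1}).
\]
Choose $K$ with $e^K>nL^2$. Finitely many dispersing functions are involved, so there are
$\theta\in S$ and an arbitrarily small $y$ such that
\[
 \bigl|\log|z_j'/z_i'|\bigr|>K\quad\text{at }\theta+\ii y
 \qquad(i,j\in\mathcal I,\ i\ne j).
\]
At this point, the term $c_iz_i'$ with the largest $|z_i'|$ has greater modulus than the
sum of the other terms. This is a contradiction.
\end{proof}

\subsection{Proof of the main theorem}

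\subsubsection{Reduction to a curve}
Suppose that the conclusion of Theorem~\ref{thm:main} fails. After shrinking $V$, we may
assume that it is affine, that the $w_i$ are regular, and that there is a nonzero
polynomial relation among the $z_i=\Psi_i(w_i)$ with regular coefficients. By Baire's
theorem we can choose $x\in M$ such that:
\begin{itemize}
\item some coefficient of the relation, and every differential $dw_i$, is nonzero at $x$;
\item each of the countably many equations (L1) that holds at $x$ holds on all of $V$.
\end{itemize}
Cutting with hyperplanes, we find an irreducible algebraic curve $C\subset V$ through $x$
that is smooth at $x$ and on which no $w_i$ is constant. The relation remains nontrivial
on $C$.

No pair is linked on the germ of $C$ at $x$. Indeed, suppose that $w_i,w_j$ are. Then (L1)
holds on $V$, so $(w_i,w_j)$ maps $V$ into a smooth irreducible curve in $(\C^*)^2$. The
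germ of $C$ maps onto a nonempty open subset of that curve. On the preimage of this subset
in $M$, the pair $(z_i,z_j)$ lies in the curve given by (L2). By the identity theorem it
does so on all of $M$, contrary to the hypothesis.

We may therefore assume that $V$ is a compact Riemann surface and that $M$ is a small disc.

\subsubsection{Continuation to the unit circle}
Discarding some indices, we may assume that $z_1,\dots,z_n$ is a minimal algebraically
dependent family over $\C(V)$. Its ideal of relations is generated by an irreducible
polynomial $Q\in\C(V)[Z_1,\dots,Z_n]$ that involves every variable. Hence
\begin{equation}\label{eq:minimal}
 Q(z_1,\dots,z_n)\equiv0,\qquad
 \frac{\partial Q}{\partial Z_i}(z_1,\dots,z_n)\not\equiv0\quad(1\le i\le n).
\end{equation}
Let $\Omega$ be the component of $\{1<|w_i|<\infty\text{ for all }i\}$ that contains $M$.
The $z_i$ are holomorphic on $\Omega$. By the identity theorem, \eqref{eq:minimal} holds on
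every disc in $\Omega$, and no pair is linked on any such disc.

The boundary of $\Omega$ is infinite, because $\Omega$ omits a neighbourhood of each zero of
$w_1$. The union of the real algebraic curves $\{|w_i|=1\}$ is a smooth arc near all but
finitely many of its points. Choose $x_0\in\partial\Omega$ that is not one of these
exceptional points, is not a pole or critical point of any $w_i$, and is not a pole of any
coefficient of $Q$. The set
\[
 \mathcal J=\{i:|w_i(x_0)|=1\}
\]
is nonempty, and we may assume that it contains $1$. Near $x_0$, all the curves
$\{|w_i|=1\}$ with $i\in\mathcal J$ coincide.

Use the local coordinate $t$ defined by $w_1=e^{-\ii t}$. A small rectangle $R$ standing on
the real axis at $x_0$ is contained in $\Omega$. For $i\in\mathcal J$ we have
$w_i=e^{-\ii h_i}$, where the $h_i$ satisfy the assumptions of
Theorem~\ref{thm:boundary}. For $i\notin\mathcal J$, the function $z_i$ is holomorphic near
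$\overline R$. All the $z_i$ are bounded on $R$.

\subsubsection{Differentiation}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
Differentiate the identity $Q(z_1,\dots,z_n)=0$ with respect to $t$. We obtain
$c_0+\sum_{i\in\mathcal J}c_iz_i'=0$ on $R$, where
\[
 c_i=\frac{\partial Q}{\partial Z_i}(z_1,\dots,z_n),\qquad
 c_0=\frac{\partial Q}{\partial t}(z_1,\dots,z_n)+\sum_{i\notin\mathcal J}c_iz_i' .
\]
These coefficients are bounded and holomorphic on $R$, and $c_1\not\equiv0$ by
\eqref{eq:minimal}. This contradicts Theorem~\ref{thm:boundary}.
\end{proof}

\subsection{Zariski closures and difference equations}

\begin{proof}[Proof of Corollary~\ref{cor:closure}]
The constant coordinates of $V$ form the point $c$. By Theorem~\ref{thm:main}, two
nonconstant coordinates $w_i,w_j$ are linked if and only if $z_i$ and $z_j$ are
algebraically dependent over $\C$. So linking is an equivalence relation on the
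nonconstant coordinates. Let $I_1,\dots,I_r$ be its classes.

By (L1), the closure $T_s$ of the projection of $V$ to the coordinates in $I_s$ is a
translate of a one-dimensional subtorus by a torsion point, and its exponents all have the
same sign. Thus $T_s$ is a monomial curve. By (L2), $\Psi$ maps a nonempty open piece of
$T_s$ into an irreducible algebraic curve $Z_s$. (If $I_s$ has one element, then $Z_s=\C$.)
The identity theorem on $|w|>1$ gives (a).

The Zariski closure of $\Psi(M)$ is contained in the irreducible variety
$\{\Psi(c)\}\times Z_1\times\dots\times Z_r$, which has dimension $r$. Applying
Theorem~\ref{thm:main} to one coordinate from each class shows that the closure has
dimension at least $r$. So the two varieties are equal. Since $V\subset T$ and $\dim T=r$,
this proves (b).

For (c) we use the theorem of Medvedev--Scanlon~\cite[Theorem~6.24]{MS}. If $f$ is not
exceptional, then an irreducible curve that is periodic under $(f,f)$, and is neither
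horizontal nor vertical, is the graph over one of the two axes of a nonconstant polynomial
$P_0$ commuting with an iterate of $f$. By (L2), some iterate $(f^k,f^k)$ maps the curve
traced by $(z_i,z_j)$ onto such a graph. After exchanging $i$ and $j$ if necessary, we get
$P_0(f^k(z_i))=f^k(z_j)$.
\end{proof}

\begin{corollary}[Rational arguments]\label{cor:difference}
Let $f$ be admissible, and let $R_1,\dots,R_n$ be rational functions with poles at
infinity. Suppose that no two of them satisfy a relation \textup{(L1)}. Then the germs
$\Psi(R_1(w)),\dots,\Psi(R_n(w))$ at infinity are algebraically independent over $\C(w)$.
In particular, $\Psi$ satisfies no algebraic difference equation over $\C(w)$ for the shift
$w\mapsto w+1$, or for $w\mapsto qw$ when $q\in\C^*$ is not a root of unity.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $V=\C$ and $M=\{|w|>r\}$ for large $r$. For the last
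assertion take $R_k(w)=w+k$ or $R_k(w)=q^kw$.
\end{proof}

\begin{remark}[The role of the hypotheses]
Connectedness of the Julia sets makes each $\Psi_i$ univalent up to the unit circle, and
Lemma~\ref{lem:basic} rests on this. Non-exceptionality enters the proof of
Theorem~\ref{thm:main} only through Corollary~\ref{cor:nondeg}. It cannot be dropped,
since the B\"ottcher function of an exceptional polynomial is algebraic.
\end{remark}

\begin{remark}[Scope of the results]\label{rem:scope}
The Ax--Schanuel statement concerns arbitrary holomorphic germs $w_i$. We use algebraicity
of the arguments only to continue a relation to a boundary arc across which all the $w_i$
and the coefficients are analytic. Theorem~\ref{thm:boundary} applies whenever such an arc
exists. For arguments defined implicitly by the relations themselves we do not know that it
exists, and the full Ax--Schanuel statement for connected Julia sets is not settled here.
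\end{remark}

\end{document}
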